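# The Máté–Nevai–Totik theorem without Szegő's condition, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Christoffel functions of every regular measure have the expected asymptotics almost everywhere. No Szegő condition is assumed, and the support may have empty interior. This is new already on the circle and on the line. The theorem holds in $\mathbb R^d$ and on real algebraic manifolds, where it also gives bulk universality and proves a conjecture of Berman and Ortega-Cerdà.

## 1. Introduction

### Previous results

Let $\mu=w\,d\theta/2\pi+\mu_s$ be a measure on the unit circle with orthonormal polynomials $\varphi_j$. Máté, Nevai and Totik [MNT] proved that

$$\lim_{n\to\infty}\frac1{n+1}\sum_{j=0}^n|\varphi_j(e^{i\theta})|^2=\frac1{w(\theta)}\quad\text{for a.e. }\theta,\tag{1}$$

provided that Szegő's condition $\log w\in L^1$ holds. Almost everywhere boundedness of these means had been proved under the same condition in [MN]. Totik [T1] treated regular measures on the line, on intervals where $\log w$ is integrable. Findley [Fd] and Totik [T2] obtained the sine kernel limit under such hypotheses.

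For a regular measure with $w>0$ a.e. on an interval, Simon [Si] proved convergence in $L^1$ there and identified the pointwise lower limit. He left the upper limit open [Si, §4]. Avila, Last and Simon [ALS] treated ergodic Jacobi matrices. Eichinger, Lukić and Simanek [ELS] proved the sine kernel limit a.e. on $\{w>0\}$ in general, but at the implicit scale $1/K_n(x,x)$, whose size they do not determine.

In several variables, Berman, Boucksom and Witt Nyström [BBW] proved weak convergence on the diagonal for Bernstein–Markov measures. Finski [Fi] proved weak localization near the diagonal. Pointwise limits were known for model domains such as the ball and the simplex; see Kroó and Lubinsky [KL].

Berman and Ortega-Cerdà [BO, §1.7] conjectured a.e. convergence for volume measures on compact real algebraic manifolds and on convex domains, and they posed the universality problem. The strongest result I know is Huang's [H]. It gives locally uniform Paley–Wiener limits on centrally symmetric convex bodies, for positive continuous densities.

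### Setting

Let $X\subset\mathbb C^m$ be an irreducible algebraic variety of dimension $d\ge1$, defined over $\mathbb R$. Assume that $M=X\cap\mathbb R^m$ is nonempty and consists of smooth points of $X$. The main examples are $M=\mathbb R^d$ and the circle. Let $\mathcal P_n$ be the space of restrictions to $X$ of complex polynomials of degree at most $n$.

Local statements refer to holomorphic charts that commute with conjugation, so that $M$ becomes $\mathbb R^d$. Translations, gradients and Lebesgue measure are taken in such a chart. We write $\|t-x\|$ for the distance in $\mathbb R^m$.

Let $E\subset M$ be compact and of positive Lebesgue measure. Its extremal function $V_E$ is the upper semicontinuous regularization of

$$\sup\{n^{-1}\log|p| : n\ge1,\ p\in\mathcal P_n,\ \|p\|_E\le1\}.$$

With $dd^c=2i\partial\bar\partial$, put

$$\mathrm{MA}(u_1,\dots,u_d)=\frac{dd^cu_1\wedge\dots\wedge dd^cu_d}{d!\,(2\pi)^d},\qquad \mu_E=\mathrm{MA}(V_E,\dots,V_E).$$

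Let $\omega_E$ be the density of the absolutely continuous part of $\mu_E$. For $E\subset\mathbb R$ this is the usual equilibrium density.

For $x\in E$ define

$$D_x=\overline{\operatorname{conv}}\,\{\nabla p(x)/k : k\ge1,\ p\in\mathcal P_k\text{ real},\ \|p\|_E<1\}.$$

This set is symmetric and has nonempty interior. Let $h_x$ be its support function.

Let $\mu=w\,dt+\mu_s$ be a finite positive measure with support $E$. Let $K_n$ be the reproducing kernel of $\mathcal P_n\subset L^2(\mu)$. The Christoffel function is

$$\lambda_n(z)=\frac1{K_n(z,z)}=\min\Big\{\int|p|^2d\mu : p\in\mathcal P_n,\ p(z)=1\Big\}.$$

We call $\mu$ *regular* if $\limsup\frac1{2n}\log K_n(z_n,z_n)\le V_E(z)$ whenever $z_n\to z$ in the smooth part of $X$. On the line and the circle this is Stahl–Totik regularity [ST, §3.2]. Every Bernstein–Markov measure is regular.

### New results

**Theorem A.** Let $\mu$ be regular. Then

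$$\lim_{n\to\infty} n^d\lambda_n(x)=\frac{w(x)}{\omega_E(x)}\quad\text{for a.e. }x\in E.\tag{2}$$

For a.e. $x$ with $w(x)>0$, locally uniformly in $z,z'\in\mathbb C^d$,

$$\frac1{n^d}K_n\Big(x+\frac zn,\,x+\frac{z'}n\Big)\longrightarrow\frac1{(2\pi)^d\,w(x)}\int_{D_x}e^{i\xi\cdot(z-\overline{z'})}\,d\xi.\tag{3}$$

At the same points, for every sequence $T_n\to\infty$,

$$\int_{\|t-x\|>T_n/n}\frac{|K_n(t,x)|^2}{K_n(x,x)}\,d\mu(t)\longrightarrow0.\tag{4}$$

**Theorem B.** For every $\mu$, regular or not, and a.e. $x$ with $w(x)>0$,

$$\frac{\omega_E(x)}{w(x)}\le\liminf_{n\to\infty}\frac{K_n(x,x)}{n^d}\le\limsup_{n\to\infty}\frac{K_n(x,x)}{n^d}<\infty.$$

**Theorem C.** For a.e. $x\in E$, the set $D_x$ is bounded, $\omega_E(x)=(2\pi)^{-d}|D_x|>0$, and

$$r^{-1}V_E(x+rz)\to h_x(\operatorname{Im}z)\quad\text{in }L^1_{\rm loc}(\mathbb C^d)\text{ as }r\downarrow0.$$

**Corollary D.**

1. Formula (1) holds for every regular measure whose support is the whole circle. In particular, it holds whenever $w>0$ a.e.
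2. For a bounded half-line Jacobi matrix and a.e. energy at which its spectral density is positive, every solution $\psi$ of the eigenvalue recurrence satisfies $\sum_{j\le n}|\psi_j|^2=O(n)$.

The volume measures considered in [BO] are Bernstein–Markov, so (2) proves the conjecture stated there. The density formula in Theorem C extends the one for convex bodies [BT2, BLMR] to arbitrary compact sets. Last and Simon [LS] proved the bound in Corollary D(2) along a subsequence. Our results are almost everywhere statements, and we claim no uniformity in $x$.

### Method

For the localization (4), we use the principle of Finski's proof in [Fi]. If damping the measure away from a point does not change the diagonal asymptotics, then extremality forces the peak section to localize at that point. In §6 we apply this at scale $1/n$.

Theorem A requires turning the weak diagonal theorem of [BBW], which is also Finski's input, into a pointwise one. That is done in §§3–5. The main new estimate is Proposition 4, in which a Marcinkiewicz integral takes the place of the Szegő function.

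Comparison of measures and normal families in Paley–Wiener spaces go back to Lubinsky [L1, L2]. Our trial polynomials are related to Totik's polynomial pullbacks [T1] and to Huang's Chebyshev products [H].

## 2. Standard facts

We write psh for plurisubharmonic. We use $L^1_{\rm loc}$ compactness of bounded families of psh functions, Hartogs' lemma, and the following facts. For (P2)–(P4) see [BT1, BT2, GZ].

**(P1)** [Sa, Z] The function $V_E$ is nonnegative, locally bounded and psh on the smooth part of $X$. It equals the unregularized supremum outside a pluripolar set, and $\mu_E$ is carried by $E$. Pluripolar sets are Lebesgue null in $M$. By definition, $V_E(\bar z)=V_E(z)$ and $|p|\le\|p\|_Ee^{nV_E}$ for $p\in\mathcal P_n$.

**(P2)** For bounded psh functions, MA does not charge pluripolar sets and is continuous under a.e. increasing limits. For a test function $\chi$ in a ball and uniformly bounded psh functions on that ball, $\int\chi\,\mathrm{MA}(u_1,\dots,u_d)$ is Lipschitz in each $u_j$ for the supremum norm.

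**(P3)** If $u\le v$ and all functions are bounded and psh, then $\mathrm{MA}(u,u_2,\dots,u_d)\le\mathrm{MA}(v,u_2,\dots,u_d)$ on the set $\{u=v\}$.

**(P4)** Let $h_1,\dots,h_d$ be the support functions of compact convex sets $D_1,\dots,D_d$, viewed as functions of $\operatorname{Im}z$. Then $\mathrm{MA}(h_1,\dots,h_d)$ is Lebesgue measure on $\mathbb R^d$ multiplied by $(2\pi)^{-d}\operatorname{Vol}(D_1,\dots,D_d)$, where Vol is the mixed volume.

**(P5)** [BBW, Theorem B] Let $\sigma$ be a measure whose support $L\subset M$ is compact and has positive Lebesgue measure. Suppose that $\|p\|_L\le e^{o(n)}\|p\|_{L^2(\sigma)}$ on $\mathcal P_n$. Then $n^{-d}K_n^\sigma(t,t)\,d\sigma(t)\to\mu_L$ weakly.

For varieties this is the form used in [BO, §1.6]. It follows by applying [BBW] on a resolution of the projective closure of $X$. Indeed, multiplication by a fixed element of the conductor with no zeros on $M$ turns sections into polynomials. The two spaces therefore have the same envelopes and Bernstein–Markov measures, and their dimensions differ by $O(n^{d-1})$.

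**(P6)** (Lebesgue–Besicovitch.) Let $\nu$ be a Radon measure on an open subset of $\mathbb R^d\times\mathbb R^k$. Let $\nu'$ be the density of its absolutely continuous part with respect to Lebesgue measure $dt$ on $\mathbb R^d\times\{0\}$. For a.e. $x\in\mathbb R^d$ in that open set, $r^{-d}\nu(x+r\,\cdot)\to\nu'(x)\,dt$ locally in total variation.

**(P7)** [SW, Theorem III.4.9] Let $D$ be a symmetric convex body with support function $h$. Suppose that $f$ is entire, $f\in L^2(\mathbb R^d)$, and $\log|f(z)|\le h(\operatorname{Im}z)+o(|z|)$. Then $f$ belongs to

$$PW(D)=\Big\{\int_D\varphi(\xi)e^{i\xi\cdot z}d\xi : \varphi\in L^2(D)\Big\}.$$

By the same theorem, an entire function of exponential type that lies in $L^2(\mathbb R^d)$ has compact spectrum. The reproducing kernel of $PW(D)$ is $S_D(z,z')=(2\pi)^{-d}\int_De^{i\xi\cdot(z-\overline{z'})}d\xi$.

## 3. A growth estimate

Let $B(t,r)\subset\mathbb R^d$ and $\mathbb B(t,r)\subset\mathbb C^d$ denote closed balls, and put $N_u(t,r)=\sup_{\mathbb B(t,r)}u$. For $0\le\phi\in C_c^\infty(\mathbb R^d)$ with $\int\phi=1$, put

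$$u^\phi(z)=\int_{\mathbb R^d} u(z+s)\phi(s)\,ds.$$

**Lemma 1.** If locally uniformly bounded psh functions $u_j$ converge in $L^1_{\rm loc}$ to a psh function $u$, then $u_j^\phi\to u^\phi$ locally uniformly, and these functions are continuous.

*Proof.* The functions $u_j^\phi$ are psh. Their first and second derivatives in $\operatorname{Re}z$ are locally uniformly bounded. Plurisubharmonicity then bounds their Hessians in $\operatorname{Im}z$ from below. Bounded semiconvex functions are locally Lipschitz, so the $u_j^\phi$ are locally equi-Lipschitz. (Apply this first to their standard mollifications, which decrease to them.) The same holds for $u^\phi$, and Arzelà–Ascoli finishes the proof. ∎

**Lemma 2.** For $\kappa>0$ there is $\alpha=\alpha(d,\kappa)\in(0,1)$ with the following property. If $u\ge0$ is psh near $\mathbb B(t,2\rho)$ and $|\{u=0\}\cap B(t,\rho)|\ge\kappa|B(t,\rho)|$, then

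$$N_u(t,\rho)\le2^{-\alpha}N_u(t,2\rho).$$

*Proof.* Otherwise, after scaling, there are such functions with $0\le u_j\le1$ on $\mathbb B(0,2)$ and $N_{u_j}(0,1)\to1$. By Hartogs' lemma and the maximum principle, a subsequence tends to $1$ in $L^1_{\rm loc}$. Choose $\phi$ supported in $B(0,3/2)$ and positive on $B(0,1)$. Lemma 1 gives $\int(1-u_j)\phi\to0$, which contradicts the hypothesis on the zero sets. ∎

Define

$$I_u(r,R)=\int_{B(0,4R)}\frac{u(s)\,ds}{(r+|s|)^{d+1}}.$$

**Lemma 3.** Let $h$ be a seminorm on $\mathbb R^d$, and put $\|h\|=\max_{|y|=1}h(y)$. Let $u$ be psh near $\mathbb B(0,4R)$, with $0\le u(z)\le h(\operatorname{Im}z)+\eta R$ on that ball. Then for $|z|\le r\le R/2$ and $0<\tau\le1$,

$$u(z)\le h(\operatorname{Im}z)+r\big(\tau\|h\|+2\eta+C_d\,\tau^{-2d}I_u(r,R)\big).$$

*Proof.* For $a,b\in B(0,2)$, consider the subharmonic function $u(ra+\zeta b)-h(b)\operatorname{Im}\zeta$ on the upper half-disc of radius $R$. Seen from $ir$, the semicircle has harmonic measure $\frac4\pi\arctan(r/R)\le2r/R$. On the diameter, harmonic measure is at most that of the half-plane. Hence

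$$u(r(a+ib))\le rh(b)+2\eta r+\frac1\pi\int_{-R}^Ru(ra+tb)\frac{r\,dt}{r^2+t^2}.$$

Average over $a+ib\in\mathbb B(z/r,\tau)$. The average of the left side is at least $u(z)$, and $rh(b)\le h(\operatorname{Im}z)+r\tau\|h\|$.

In the last term, enlarge the domain of $(a,b)$ to $B(0,2)^2$, at the cost of a factor $C\tau^{-2d}$. For fixed $t$, the image of $da\,db$ under $s=ra+tb$ has density at most $C(r+|t|)^{-d}$. It is supported in $|s|\le2(r+|t|)\le4R$. The lemma now follows from

$$\int_{r+|t|\ge|s|/2}(r+|t|)^{-d-2}\,dt\le C(r+|s|)^{-d-1}.\qquad∎$$

Fix a compact set $F\subset\mathbb R^d$ and constants $\kappa,r_0,A>0$. Call $u$ *$\delta$-admissible* if:

- $u$ is psh near the closed complex $2r_0$-neighbourhood of $F$, and $0\le u\le A$ on that neighbourhood;
- $|\{u=0\}\cap B(t,\rho)|\ge\kappa|B(t,\rho)|$ for all $t\in F$ and $\delta\le\rho\le r_0$.

Iterating Lemma 2 gives

$$N_u(t,\rho)\le2(\rho/\rho')^\alpha N_u(t,\rho')\qquad(t\in F,\ \delta\le\rho\le\rho'\le r_0).\tag{5}$$

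We improve this Hölder bound to a Lipschitz bound at almost every point of $F$. Consider the Marcinkiewicz integral

$$J_x(R)=\int_{B(0,4R)}\frac{\operatorname{dist}(x+s,F)^\alpha}{|s|^{d+\alpha}}\,ds.$$

For $t\notin F$ we have $\int_F|t-x|^{-d-\alpha}dx\le C\operatorname{dist}(t,F)^{-\alpha}$. By Fubini, $J_x(1)<\infty$ for a.e. $x\in F$. At such points $J_x(R)\to0$ as $R\to0$.

**Proposition 4.** Let $x\in F$ and $J_x(1)<\infty$. There are $C,\delta_0>0$ such that every $\delta$-admissible $u$ with $\delta\le\delta_0$ satisfies

$$u(x+z)\le C(|z|+\delta)\qquad(|z|\le r_0),\tag{6}$$

$$I_{u(x+\cdot)}(r,R)\le C\big(J_x(R)+(\delta/r)^\alpha\big)\qquad(\delta\le r\le R\le r_0/15).\tag{7}$$

The constants are uniform over those $x$ for which $B(x,r_0)\subset F$.

*Proof.* Take $x=0$. For $T\ge1$ with $T\delta\le r_0$, put

$$\Gamma_T=\sup_{T\delta\le r\le r_0}\frac{N_u(0,r)}r<\infty.$$

Let $T\delta\le r\le R\le r_0/15$ and $s\in B(0,4R)$. Let $t\in F$ be a point nearest to $s$. Apply (5) with $\rho=\operatorname{dist}(s,F)+\delta$ and $\rho'=|s|+r$. Since $\mathbb B(t,\rho')\subset\mathbb B(0,3\rho')$ and $3\rho'\le r_0$, we get

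$$u(s)\le6\Gamma_T\,(\operatorname{dist}(s,F)+\delta)^\alpha(|s|+r)^{1-\alpha}.$$

Integration gives

$$I_u(r,R)\le C_1\Gamma_T\big(J_0(R)+(\delta/r)^\alpha\big),\tag{8}$$

where $C_1$ depends only on $d$ and $\alpha$.

For $r\le R/2$, apply Lemma 3 with $h=0$, $\tau=1$ and $\eta=A/R$. For $r>R/2$, use $u\le A$. Together these give

$$\Gamma_T\le\frac{2A}R+C_dC_1\big(J_0(R)+T^{-\alpha}\big)\Gamma_T.$$

Choose $R$ small and $T$ large, independently of $u$ and $\delta$, so that the coefficient of $\Gamma_T$ on the right is at most $1/2$. Then $\Gamma_T\le4A/R$, which proves (6) with $\delta_0=r_0/T$.

Now (6) bounds $\Gamma_1$, so (8) with $T=1$ gives (7). Finally, if $B(x,r_0)\subset F$, then $J_x(R)=0$ for $R\le r_0/15$. This gives the uniformity. ∎

Call a measurable set $G$ *thick along $F$* if $|G\cap B(t,\rho)|\ge2\kappa|B(t,\rho)|$ for all $t\in F$ and $\rho\le r_0$. We always take $r_0$ so small that the closed complex $2r_0$-neighbourhood of $F$ lies in the chart.

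Call $x$ a *good point of $G$* if $G$ is thick along some compact set $F\ni x$ such that $x$ is a density point of $F$ and $J_x(1)<\infty$. By the theorems of Lebesgue and Egorov, almost every point of $G$ is good.

**Lemma 5.** Let $G$ be thick along $F$, and let $\nu\ge c\,1_G\,dt$ with $c>0$. There are $\Lambda$ and $A$ such that, if $n\ge1/r_0$, $p\in\mathcal P_n$ and $n^d\int|p|^2d\nu\le1$, then

$$u=n^{-1}\log^+(|p|/\Lambda)$$

is $(1/n)$-admissible.

*Proof.* For $\Lambda$ large, Chebyshev's inequality gives

$$|G\cap\{|p|>\Lambda\}|\le(c\Lambda^2n^d)^{-1}\le\kappa|B(0,1/n)|.$$

This proves the condition on the zero set of $u$.

Fix $t\in F$. By (P1) for the set $B(t,r_0)$, we have $u\le N_u(t,r_0)+A_0$ on the complex $2r_0$-neighbourhood of $F$, with $A_0$ independent of $p$ and $n$. Lemma 2 gives $N_u(t,r_0)\le2^{-\alpha}(N_u(t,r_0)+A_0)$. Hence $u$ is uniformly bounded. ∎

## 4. Trial polynomials

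Fix $x\in E$. Applying the definition of $D_x$ to the real parts of the polynomials $e^{i\theta}p$ gives

$$|\partial_yp(x)|\le k\,h_x(y)\,\|p\|_E\qquad(p\in\mathcal P_k,\ y\in\mathbb R^d).\tag{9}$$

**Localizing factors.** Let $Z_1,\dots,Z_m$ be the ambient coordinates, let $\Delta=\operatorname{diam}E$, and let $\varepsilon>0$. Let $k$ be the odd integer with $k-1\le\varepsilon\Delta n<k+1$. Then $\psi_k(s)=\sin(k\arcsin s)/(ks)$ is an even polynomial of degree $k-1$. Put

$$q_n=\prod_{l=1}^m\psi_k\Big(\frac{Z_l-Z_l(x)}\Delta\Big)^d,\qquad g(z)=\prod_{l=1}^m\Big(\frac{\sin(\nabla Z_l(x)\cdot z)}{\nabla Z_l(x)\cdot z}\Big)^d.$$

We have $\deg q_n\le c_0\varepsilon n$ with $c_0=md\Delta$. Also $q_n(x)=1$, $\nabla q_n(x)=0$, and

$$|q_n(t)|\le\min\{1,\ C_\varepsilon(n\|t-x\|)^{-d}\}\qquad(t\in E).\tag{10}$$

Finally, $q_n(x+z/n)\to g(\varepsilon z)$ locally uniformly. The function $g$ satisfies $g(0)=1$, $g\in L^2(\mathbb R^d)$, and $|g|\le1$ on $\mathbb R^d$.

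**Lemma 6.** Let $0<\theta<1$ and $\xi\in\theta\operatorname{int}D_x$. There are polynomials $e_n$ of degree at most $\theta n$, uniformly bounded on $E$, such that $e_n(x+z/n)\to e^{i\xi\cdot z}$ locally uniformly.

*Proof.* We can write $\xi$ as a finite sum $\sum c_l\nabla p_l(x)/k_l$, where $c_l>0$, $\sum c_l\le\theta$, and $p_l,k_l$ are as in the definition of $D_x$. By taking products, it suffices to treat one term $c\nabla p(x)/k$ using degree at most $cn$.

Put $\vartheta=\arccos p$, $\vartheta_0=\vartheta(x)$ and $j=\lfloor cn\sin\vartheta_0/k\rfloor$. The function

$$e_n=e^{ij\vartheta_0}\Big(\cos j\vartheta-i\sin\vartheta_0\,\frac{\sin j\vartheta}{\sin\vartheta}\Big)$$

is a polynomial of degree at most $j$ in $p$. It is uniformly bounded on $E$ because $\|p\|_E<1$. Since $\nabla\vartheta(x)=-\nabla p(x)/\sin\vartheta_0$, it has the required limit. ∎

**Proposition 7.** Suppose that $D_x$ is bounded and that (P6) holds for $\mu$ at $x$. If $z_n\to z'$ in $\mathbb C^d$, then

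$$\ell:=\limsup_{n\to\infty} n^d\lambda_n(x+z_n/n)\le\frac{w(x)}{S_{D_x}(z',z')}.$$

*Proof.* Fix $\theta<1$ and $\varepsilon$ with $c_0\varepsilon\le1-\theta$. Let $\Sigma$ be a finite linear combination of exponentials with frequencies in $\theta\operatorname{int}D_x$. Multiply the corresponding combination of the polynomials from Lemma 6 by $q_n$. This gives $P_n\in\mathcal P_n$ with $P_n(x+z/n)\to f(z)=g(\varepsilon z)\Sigma(z)$.

We have $\mu\{\|t-x\|\le r\}\le Cr^d$ for all $r>0$. By (10), the region $\|t-x\|>T/n$ therefore contributes $O(T^{-d})$ to $n^d\int|P_n|^2d\mu$. Together with (P6), this gives $n^d\int|P_n|^2d\mu\to w(x)\|f\|_2^2$. Hence, if $f(z')\ne0$,

$$\ell\le w(x)\|f\|_2^2/|f(z')|^2.\tag{11}$$

Let $\varphi\in C_c(\operatorname{int}D_x)$, and let $\Sigma$ run through Riemann sums of $f_\varphi(z)=\int\varphi(\xi)e^{i\xi\cdot z}d\xi$. These sums are uniformly bounded on $\mathbb R^d$. Dominated convergence extends (11) first to $g(\varepsilon\,\cdot)f_\varphi$ and then, as $\varepsilon\to0$, to $f_\varphi$. Finally let $\varphi\to e^{-i\xi\cdot\overline{z'}}$ in $L^2(D_x)$. ∎

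## 5. Proof of Theorem C

Write $V=V_E$ and $V_r(z)=V(x+rz)/r$. Since $V=0$ a.e. on $E$, at a good point $x$ of $E$ the function $V$ is $\delta$-admissible for every $\delta>0$. Moreover $\operatorname{dist}(x+s,F)=o(|s|)$. Thus (6) and (5) give

$$V(x+z)\le C|z|\quad(|z|\le r_0),\qquad\sup_{B(x,r)}V=o(r).\tag{12}$$

### Step 1. For a.e. $x\in E$, $V_r$ converges to a seminorm of $\operatorname{Im}z$

For $y\in\mathbb Q^d\setminus\{0\}$, the distribution

$$\nu_y=(\partial_y^2+\partial_\tau^2)\,V(s+i\tau y)$$

is a positive measure in the variables $(s,\tau)\in\mathbb R^d\times\mathbb R$. Here $\partial_y$ acts on $s$. Let $x$ be a good point at which (P6) holds for all the $\nu_y$, and write $\nu_y'(x)=2b_y$.

By (12), the functions $V_r$ are locally uniformly bounded. Let $v$ be any psh $L^1_{\rm loc}$ limit along a sequence $r\to0$. By Lemma 1 and (12), the function

$$\Phi(s,\tau)=v^\phi(s+i\tau y)-b_y|\tau|$$

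is continuous and vanishes for $\tau=0$. By (P6), $(\partial_y^2+\partial_\tau^2)\Phi=0$. So $\Phi$ is harmonic on every plane parallel to the $y$ and $\tau$ directions, and by reflection it is odd in $\tau$. It is also even in $\tau$, because $V(\bar z)=V(z)$. Hence $\Phi=0$.

By continuity, $v^\phi(z)=H(\operatorname{Im}z)$, where $H$ is even, homogeneous of degree one, and determined by the numbers $b_y$. It is convex because $v^\phi$ is psh. Since $H$ depends neither on $\phi$ nor on the sequence, $V_r\to H(\operatorname{Im}z)$ in $L^1_{\rm loc}$.

Let $D_x^+$ be the compact convex set with support function $H$.

### Step 2. A mixed volume inequality

We show that for a.e. $x\in E$,

$$D_x\subset D_x^+,\qquad|D_x^+|^{1/d}\,|D_x|^{1-1/d}\le(2\pi)^d\omega_E(x).\tag{13}$$

Enumerate the pairs $(p_l,k_l)$ in which $p_l\in\mathcal P_{k_l}$ has rational coefficients and $\|p_l\|_E<1$. Let $\gamma=|\operatorname{Im}\arccos|$ be the Green function of $[-1,1]$, and put

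$$W_j=\max_{l\le j}\gamma(p_l)/k_l.$$

Composing $p_l$ with Chebyshev polynomials shows that $W_j\le V$. Equality holds on $E$ outside a pluripolar set. By (P2) and (P3),

$$\mathrm{MA}(V,W_j,\dots,W_j)\le\mu_E\quad\text{on }E.\tag{14}$$

The functions $W_{j,r}(z)=W_j(x+rz)/r$ converge locally uniformly to $H_j(\operatorname{Im}z)$, where $H_j$ is the support function of

$$\Pi_j=\operatorname{conv}\Big\{\pm\frac{\nabla p_l(x)}{k_l\sqrt{1-p_l(x)^2}} : l\le j\Big\}.$$

Thus $\Pi_j\subset D_x^+$. The closure of the increasing union $\bigcup_j\Pi_j$ contains $D_x$, which proves the inclusion in (13).

Next, $\mathrm{MA}(V_r,W_{j,r},\dots,W_{j,r})\to\mathrm{MA}(H,H_j,\dots,H_j)$. Indeed, by (P2) we may replace $W_{j,r}$ and $H_j$ by one smooth convex function of $\operatorname{Im}z$, with arbitrarily small error. After that, $L^1_{\rm loc}$ convergence of $V_r$ suffices.

Now (P4), (P6) and (14) give $\operatorname{Vol}(D_x^+,\Pi_j,\dots,\Pi_j)\le(2\pi)^d\omega_E(x)$ for a.e. $x\in E$. By Minkowski's inequality, the left side is at least $|D_x^+|^{1/d}|\Pi_j|^{1-1/d}$. Letting $j\to\infty$ proves (13).

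In particular, the lower semicontinuous function $x\mapsto|D_x|$ is locally integrable on $E$.

### Step 3. Neighbourhoods of $E$

Let $L\subset M$ be a finite union of closed coordinate balls with $E\subset\operatorname{int}L$. We show that

$$\mu_L\le(2\pi)^{-d}|D_t|\,dt\quad\text{on }E.\tag{15}$$

Here $D_t$ still refers to $E$.

Let $\sigma$ be the Riemannian volume on $L$, with density $\sigma'$ in the chart. Consider polynomials $p_n\in\mathcal P_n$ with $n^d\int|p_n|^2d\sigma\le1$. Lemma 5 and (5), applied to each ball of $L$, give $\|p_n\|_L\le Ce^{Cn^{1-\alpha}}$. Thus (P5) applies to $\sigma$.

Cover $E$ by finitely many small balls inside $L$. The uniform case of Proposition 4 gives, for large $n$,

$$|p_n(t+z/n)|\le Ce^{C|z|}\qquad(|z|\le cn),\tag{16}$$

uniformly for $t$ in a neighbourhood of $E$ in $M$.

Fix $x\in E$ with $D_x$ bounded. By (16), the functions $p_n(x+z/n)$ form a normal family. Any subsequential limit $f$ has exponential type and satisfies $\sigma'(x)\|f\|_2^2\le1$. So $f=\int\varphi(\xi)e^{i\xi\cdot z}d\xi$ for some compactly supported $\varphi\in L^2$. We claim that $\varphi$ vanishes outside $D_x$.

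Since $x$ is a smooth point, there are polynomial vector fields $Y_1,\dots,Y_d$ tangent to $X$ with $Y_l(x)=\partial_l$. For a polynomial $Q$ in $d$ variables, put

$$\tilde p_n=Q\big(Y_1/(in),\dots,Y_d/(in)\big)\,p_n,$$

with any fixed ordering of the factors. Then $\tilde p_n$ has degree at most $n+O(1)$. By (16) and Cauchy's estimates, it is uniformly bounded on $E$. Along the subsequence,

$$\tilde p_n(x+z/n)\to\int Q(\xi)\varphi(\xi)e^{i\xi\cdot z}d\xi.$$

By (10), $\limsup\|q_n\tilde p_n\|_E\le\int|Q\varphi|$. Apply (9) to $q_n\tilde p_n$, let $n\to\infty$, and then let $\varepsilon\to0$. This gives

$$\Big|\int(\xi\cdot y)\,Q\varphi\,d\xi\Big|\le h_x(y)\int|Q\varphi|\,d\xi.$$

Polynomials are dense in $L^1(|\varphi|d\xi)$, so $|\xi\cdot y|\le h_x(y)$ a.e. on $\{\varphi\ne0\}$. Taking all rational $y$ proves the claim.

It follows that $\sigma'(x)|f(0)|^2\le(2\pi)^{-d}|D_x|$. Choosing $p_n$ extremal at $x$, we obtain

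$$\limsup_{n\to\infty} n^{-d}K_n^\sigma(x,x)\,\sigma'(x)\le(2\pi)^{-d}|D_x|.$$

By (16), the densities on the left are uniformly bounded near $E$. Hence the weak convergence in (P5) implies convergence on every Borel subset of $E$. The reverse Fatou lemma gives (15).

### Step 4. Passage to $E$

Let $x$ be a density point of $E$ and a Lebesgue point of $1_E(t)|D_t|$. Assume also that (12) holds at $x$, and that (P6) holds there for $\mu_E$. Almost every $x\in E$ has these properties.

Put $E^r=E\cup B(x,5r)$. By (P1) and (12),

$$0\le V-V_{E^r}\le\sup_{B(x,5r)}V=o(r).$$

Take a test function $\chi\ge0$ in the open unit ball of $\mathbb C^d$ with $\int_{\mathbb R^d}\chi=1$. Put $\chi_r=r^{-d}\chi((\cdot-x)/r)$. Applying (P2) after rescaling gives

$$\int\chi_r\,d\mu_{E^r}=\int\chi_r\,d\mu_E+o(1)=\omega_E(x)+o(1).\tag{17}$$

Let $L$ be as in Step 3, with $E^r\subset\operatorname{int}L$. The function $\tilde V(z)=V_L(x+rz)/r$ is at most $C|z|$ on $\mathbb B(0,5)$ and vanishes a.e. on $B(0,5)$. Apply Lemma 3 with $h=0$ and $R=1$, centred at the points of $B(0,1)$. The integral term vanishes, so $\tilde V(z)\le C'|\operatorname{Im}z|$ on $\mathbb B(0,1)$.

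Both sides of this inequality vanish at real points. By (P3) and (P4), $\mu_L\le C''dt$ in the interior of $B(x,r)$, with $C''$ independent of $r$ and $L$. Together with (15), this gives

$$\int\chi_r\,d\mu_L\le(2\pi)^{-d}\int_E\chi_r(t)|D_t|\,dt+C''\int_{M\setminus E}\chi_r\,dt.$$

Let $L$ decrease to $E^r$ along a sequence. Then $V_L$ increases to $V_{E^r}$ outside a pluripolar set. By (P2), the same inequality holds for $\mu_{E^r}$. Letting $r\to0$ and using (17), we get

$$(2\pi)^d\omega_E(x)\le|D_x|.$$

With (13), this shows that $|D_x^+|=|D_x|=(2\pi)^d\omega_E(x)$. Nested convex bodies of equal volume coincide, so $H=h_x$. Theorem C is proved. ∎

## 6. Proofs of Theorems A and B

Almost every $x$ with $w(x)>0$ has the following properties:

- it is a good point of $G=\{w\ge1/k\}$ for some integer $k$;
- (P6) holds for $\mu$ at $x$;
- the conclusions of Theorem C hold at $x$.

Fix such a point and write $S=S_{D_x}$.

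**Proof of Theorem B.** Let $p_n\in\mathcal P_n$ satisfy $n^d\int|p_n|^2d\mu\le1$. For large $n$, Lemma 5 and (6) give

$$|p_n(x+z/n)|\le\Lambda e^{C(1+|z|)}\qquad(|z|\le r_0n).\tag{18}$$

Taking $z=0$ proves the upper bound. The lower bound follows from Proposition 7 and Theorem C. ∎

From now on, $\mu$ is regular.

**Proposition 8.** If $p_n\in\mathcal P_n$ and $n^d\int|p_n|^2d\mu=O(1)$, then the functions $p_n(x+z/n)$ form a normal family. Every subsequential limit $f$ belongs to $PW(D_x)$. Along the subsequence, for each $T>0$,

$$n^d\int_{B(x,T/n)}|p_n|^2d\mu\to w(x)\int_{B(0,T)}|f|^2.\tag{19}$$

*Proof.* We may assume that the bound is $1$. Normality follows from (18), and (19) follows from (P6). In particular, $f\in L^2(\mathbb R^d)$.

Put $u_n(z)=n^{-1}\log^+(|p_n(x+z)|/\Lambda)$ and fix $\eta>0$. By Theorem C and Hartogs' lemma, for all small $R$,

$$V_E(x+z)\le h_x(\operatorname{Im}z)+\eta R/2\quad\text{on }\mathbb B(0,4R).$$

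Regularity then gives $u_n\le h_x(\operatorname{Im}z)+\eta R$ on this ball for large $n$.

Fix $z$ with $|z|\ge1$. Apply Lemma 3 at the point $z/n$ with $r=|z|/n$, and use (7) with $\delta=1/n$. In the limit we obtain

$$\log\frac{|f(z)|}\Lambda\le h_x(\operatorname{Im}z)+|z|\Big(\tau\|h_x\|+2\eta+C\tau^{-2d}\big(J_x(R)+|z|^{-\alpha}\big)\Big).$$

Let $R\to0$ and then $\eta\to0$. Since $\tau\in(0,1]$ is arbitrary, $\log|f(z)|\le h_x(\operatorname{Im}z)+o(|z|)$. Now apply (P7). ∎

**Proof of Theorem A.** For the localization step, we apply Finski's comparison with a damping that depends on $n$. Let $T_n\to\infty$ and $z_n\to z'$, and put $x_n=x+z_n/n$. Let

$$O_n=\{t\in E : \|t-x\|>T_n/n\},\qquad \tilde\mu_n=\mu-\tfrac12\,\mu|_{O_n}.$$

Let $\tilde\lambda_n$ be the $n$-th Christoffel function of $\tilde\mu_n$. Clearly $\tilde\lambda_n\le\lambda_n$.

*The diagonal.* Suppose that $p_n\in\mathcal P_n$ and $n^d\int|p_n|^2d\tilde\mu_n=1$. Proposition 8 applies, because $\mu\le2\tilde\mu_n$. For fixed $T$, the two measures agree on $B(x,T/n)$ when $n$ is large. So (19) gives $w(x)\|f\|_2^2\le1$ for every subsequential limit $f$. Hence $|f(z')|^2\le S(z',z')/w(x)$.

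Choose $p_n$ extremal at $x_n$ and combine this bound with Proposition 7. We get

$$\lim n^d\tilde\lambda_n(x_n)=\lim n^d\lambda_n(x_n)=\frac{w(x)}{S(z',z')}.\tag{20}$$

For $z_n=0$ this is (2), since $S(0,0)=\omega_E(x)$. At almost every point of $E$ where $w=0$, (2) follows directly from Proposition 7 and Theorem C.

*Localization.* The peak polynomial $P_n=K_n(\cdot,x_n)/K_n(x_n,x_n)$ satisfies $P_n(x_n)=1$ and $\int|P_n|^2d\mu=\lambda_n(x_n)$. Testing it against $\tilde\mu_n$ gives

$$\tilde\lambda_n(x_n)\le\lambda_n(x_n)-\frac12\int_{O_n}|P_n|^2d\mu.$$

By (20), $n^d\int_{O_n}|P_n|^2d\mu\to0$. For $z_n=0$ this is (4).

*The limiting kernel.* Let $f$ be a subsequential limit of $P_n(x+z/n)$. By Proposition 8, $f\in PW(D_x)$ and $f(z')=1$. Localization holds for every sequence $T_n\to\infty$, so no mass is lost in (19). Thus (20) gives $\|f\|_2^2=1/S(z',z')$.

This is the case of equality in the Cauchy–Schwarz inequality for $f(z')=\langle f,S(\cdot,z')\rangle$. Therefore $f=S(\cdot,z')/S(z',z')$. Using (20) again, we conclude that

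$$n^{-d}K_n(x+z/n,\,x_n)\to S(z,z')/w(x)$$

locally uniformly in $z$. The convergent sequence $z_n$ was arbitrary, so (3) follows. ∎

**Proof of Corollary D.** (1) On the circle, with coordinate $\zeta=e^{i\theta}$, the space $\mathcal P_n$ consists of $\zeta^{-n}$ times the polynomials in $\zeta$ of degree at most $2n$. Hence $V_E=|\log|\zeta||$, $\mu_E=d\theta/\pi$, and $K_n(\zeta,\zeta)=\sum_{j\le2n}|\varphi_j(\zeta)|^2$ for $|\zeta|=1$.

Thus (2) gives (1) for even degrees, and monotonicity of the sums gives it for all degrees. If $w>0$ a.e., then $\mu$ is regular by the Erdős–Turán criterion [Si, Theorem 3.1].

(2) The solutions of the recurrence are spanned by the polynomials of the first and second kind. Up to a shift and a constant factor, the latter are the orthonormal polynomials of the matrix with its first row and column removed. The spectral densities of the two matrices are positive on the same set, up to a null set. Apply Theorem B to both spectral measures. ∎
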